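\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\One}{\mathbf{1}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\Adv}{\mathrm{Adv}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\head}{\mathsf{head}}
\newcommand{\tail}{\mathsf{tail}}
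\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\allowdisplaybreaks

\title{Polynomial Threshold Functions of Polynomial Degree\\ Cannot Detect Noisy Random Lifts of Ramanujan Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no polynomial threshold function of degree $n^c$ strongly distinguishes a noisy random lift of a Ramanujan graph from a uniformly random $d$-regular graph on $n$ vertices. Here $c>0$ is an absolute constant, and the polynomial is arbitrary. The previous lower bound, due to Yu, covers symmetric polynomials of logarithmic degree. Our bound holds throughout the region below the Kesten--Stigum threshold. It follows from two other results. The first is that the low-degree advantage in the configuration model is bounded up to degree $\Omega(n)$. The second is that, for any testing problem whose null distribution is a uniform permutation, bounded advantage at degree $(D\log n)^{O(1)}$ rules out all threshold functions of degree $D$.
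\end{abstract}

\tableofcontents

\section{Introduction}

Fix a $d$-regular graph $H$. Take a large random lift of $H$ and rematch a $\delta$ fraction of its edges at random. We consider the problem of telling the result apart from a uniformly random $d$-regular graph.

Kunisky and Yu \cite{KY24} conjectured that this problem has no polynomial-time solution when $H$ is Ramanujan. They showed that the conjecture implies hardness of certifying cuts, independent sets and expansion in random regular graphs. The strongest evidence so far against polynomial tests is a theorem of Yu \cite[Theorem 3.2]{Yu26}: no \emph{symmetric} polynomial threshold function (PTF) of degree $c(H)\log n$ achieves strong detection. That proof reduces a symmetric polynomial to a function of the short cycle counts, which is only possible at logarithmic degree. The first open question of \cite{Yu26} asks for a lower bound at degree $\omega(\log n)$ or $n^{\Omega(1)}$.

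We answer this question in its stronger form, and we remove the symmetry assumption.

\subsection{Our Contribution}

Let $\lambda(H)$ be the largest modulus of a nontrivial eigenvalue of the non-backtracking matrix of $H$. Our lower bounds hold under the Kesten--Stigum condition
\begin{equation}\label{eq:KS}
(1-\delta)\,\lambda(H)<\sqrt{d-1}.
\end{equation}
A Ramanujan or bipartite Ramanujan graph satisfies \eqref{eq:KS} for every $\delta>0$. When the inequality is reversed, counting cycles achieves strong detection \cite[Section 7]{Yu26}.

\begin{theorem}[PTF Hardness; Informal]
Under \eqref{eq:KS}, no PTF of degree $n^c$ achieves strong detection, where $c>0$ is an absolute constant. This holds for simple graphs and for multigraphs, in both the bipartite and the non-bipartite case.
\end{theorem}

The proof combines the next two results.

\begin{theorem}[Low-Degree Hardness; Informal]
Under \eqref{eq:KS}, the low-degree advantage between the configuration model and the noisy random lift is bounded up to degree $\Omega_{H,\delta}(n)$.
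\end{theorem}

\begin{theorem}[Transfer; Informal]
If a distribution on the symmetric group $S_N$ has bounded advantage against the uniform distribution at degree $(D\log N)^{O(1)}$, then no degree-$D$ PTF achieves strong detection between the two.
\end{theorem}

The last theorem assumes no noise, no symmetry and no bound on the coefficients of the PTF.

\subsection{Related Works}

\paragraph{Lower Bounds on Random Regular Graphs}
Lower bounds against constant levels of the local statistics hierarchy appear in \cite{BMR21,BBKMW21,KY24}. For block models with independent edges, the low-degree method is known to predict the Kesten--Stigum threshold \cite{HS17,BBKMW21}. Those calculations use the Fourier basis of a product measure, and their extension to regular graphs was posed as a problem in \cite{KY24,Wei25}. We know of no bound for noisy lifts beyond the logarithmic degree of \cite{Yu26}.

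\paragraph{Low-Degree Polynomials and Polynomial Threshold Functions}
Diakonikolas, Kane, Liu and Pittas \cite{DKLP25} proved the first testing lower bounds against PTFs, for non-Gaussian component analysis. Their argument uses the random hidden direction of that problem. Consequences of a low-degree bound for certain symmetric or planted-subgraph problems with noise are derived in \cite{HKKLMT26,CL26}. A low-degree bound does not rule out all efficient algorithms \cite{BHJK25,Mao26}. We show that, after a polynomial loss in the degree, it does rule out PTFs.

\paragraph{Structure of Polynomial Threshold Functions}
Bounded independence fools PTFs of constant degree \cite{DGJSV10,DKN10,Kan11}. Random restrictions make a polynomial nearly constant, with polynomial dependence on the degree in Gaussian space \cite{OST20,KM22} and with much worse dependence on the cube \cite{KKL17}. OpenAI \cite{OAI26} recently proved the asymptotic Gotsman--Linial conjecture. Our Lemma~\ref{lem:angle} is a vector-valued bound of the same form, and we credit to that work the idea of comparing the degree filtration of the cube with a reweighted copy. We give a full proof of the version we need. Our strategy of certifying an approximating polynomial under a second measure is in the spirit of \cite{Baz09,Bra10}.

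\subsection{Open Questions}

\begin{enumerate}
\item Our exponent $c$ is very small. Does PTF hardness hold up to degree $\Omega(n)$?
\item What happens when \eqref{eq:KS} is an equality?
\item Can the decomposition of Section~\ref{sec:tools} be used to prove sum-of-squares lower bounds on random regular graphs?
\end{enumerate}

\section{Preliminaries}

Logarithms are natural, and $(m)_u=m(m-1)\cdots(m-u+1)$. Norms and inner products of functions refer to the uniform probability measure. The constant $C$ may change from line to line. It may depend on $H$ and $\delta$ in statements about lifts, and it is absolute elsewhere.

\subsection{Configuration Model and Noisy Random Lift}

Fix $d\ge3$ and a connected $d$-regular graph $H$ on $k$ vertices. As in \cite{Yu26}, $H$ may have parallel edges and half-loops. A half-loop contributes $1$ to the degree and $1$ to the diagonal of the adjacency matrix. Let $\vec E$ be the set of $kd$ directed edges of $H$. Let $\iota$ be the reversal map on $\vec E$, which fixes the half-loops.

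We treat the bipartite and non-bipartite cases together. Let $n=km$, with $m$ even if $H$ has half-loops. If $H$ is bipartite, put $b=2$ and split $[n]$ into two equal \emph{sides}, corresponding to the sides of $H$. Otherwise put $b=1$, so that there is one side. Each vertex in $[n]$ carries $d$ stubs, giving $N=dn$ stubs. A \emph{matching} is a set of disjoint pairs of stubs, and if $b=2$ each pair must join the two sides. Let $\sM_j$ be the set of matchings with $j$ pairs, and let $V(A)$ be the set of stubs covered by a matching $A$. A perfect matching defines a $d$-regular multigraph on $[n]$.

\begin{definition}[Configuration Model]
$\sQ$ is the uniform distribution on perfect matchings.
\end{definition}

\begin{definition}[Noisy Random Lift]
Choose a uniform side-preserving map $x:[n]\to V(H)$ with all fibers of size $m$. At each vertex $v$, color the stubs by a uniform bijection with the directed edges leaving $x_v$. Call this coloring $\sigma$. Choose a uniform perfect matching in which every stub of color $a$ is paired with a stub of color $\iota a$. Its law is $\sP_0$. Then delete $r=\lceil\delta N/2\rceil$ uniformly chosen pairs, and complete the matching uniformly at random. The law of the result is $\sP$.
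\end{definition}

These are the models of \cite{Yu26}, except that our $n$ and $k$ count both sides in the bipartite case. Let $\sQ^S$ and $\sP^S$ be the two laws conditioned on the graph being simple.

\begin{fact}[{\cite[Corollary 3.7]{Yu26}}]\label{fact:simple}
For fixed $H$ and $\delta$, we have $\liminf_{n\to\infty}\sP(\text{the graph is simple})>0$.
\end{fact}

Define symmetric matrices indexed by $\vec E$ by
\[
J(a,a')=\One\{a'=\iota a\},\qquad R(a,a')=\One\{\tail(a)=\tail(a'),\ a\ne a'\}.
\]
The non-backtracking matrix is $B=JR$. Let $\sT$ be the $b$-dimensional space of vectors whose value at $a$ depends only on the side of $\tail(a)$. Let $\Pi$ be the orthogonal projection onto $\sT^\perp$. It commutes with $J$ and $R$. We define $\lambda(H)$ to be the spectral radius of $B\Pi$.

The graph $H$ is (bipartite) Ramanujan if all its adjacency eigenvalues other than $\pm d$ have modulus at most $2\sqrt{d-1}$.

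\begin{fact}\label{fact:ramanujan}
If $H$ is Ramanujan or bipartite Ramanujan, then $\lambda(H)\le\sqrt{d-1}$.
\end{fact}

\begin{proof}
This is the Ihara--Bass relation. Suppose $Bv=zv$ with $0\ne v\perp\sT$ and $z^2\neq1$. Put $h(u)=\sum_{\tail(a)=u}v(a)$. Then $zv(a)+v(\iota a)=h(\head(a))$, so $(z^2-1)v(a)=zh(\head(a))-h(\tail(a))$. Hence $h\ne0$. Summing over the edges leaving a vertex shows that $z\ne0$ and that $h$ is an adjacency eigenvector with eigenvalue $z+(d-1)/z$. Since $h$ sums to zero on each side, this eigenvalue lies in $[-2\sqrt{d-1},2\sqrt{d-1}]$. Therefore $|z|=\sqrt{d-1}$.
\end{proof}

\subsection{Computational Complexity of Hypothesis Testing}

On perfect matchings $M$, let $\Pol_j$ be the space of polynomials of degree at most $j$ in the variables $Y_{st}=\One\{\{s,t\}\in M\}$. It is spanned by the monomials $Y^A=\One\{A\subseteq M\}$ with $|A|\le j$. It contains every polynomial of degree at most $j$ in the adjacency matrix. On $S_N$, we define $\Pol_j$ in the same way from the variables $X_{ia}(\pi)=\One\{\pi(i)=a\}$. In both settings, \emph{level $j$} is the space $\Pol_j\cap\Pol_{j-1}^\perp$.

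\begin{definition}[PTF and Strong Detection]
A degree-$D$ PTF is a test $\One\{f\ge0\}$ with $f\in\Pol_D$. A sequence of tests achieves strong detection if both of its error probabilities tend to zero.
\end{definition}

\begin{definition}[Low-Degree Advantage]
Let $\mu$ be the uniform distribution and $\nu$ any distribution on the same space. Let $\sL^{\le K}$ be the orthogonal projection of $d\nu/d\mu$ onto $\Pol_K$. The degree-$K$ advantage is
\[
\Adv_{\le K}(\mu,\nu)=\sup_{0\ne g\in\Pol_K}\frac{\EE_\nu g}{\|g\|_2}=\|\sL^{\le K}\|_2\ge1 .
\]
\end{definition}

\subsection{Analysis on the Cube and the Symmetric Group}

\begin{fact}[Hypercontractivity {\cite[Chapter 9]{OD14}}]\label{fact:hyper}
Let $g:\{0,1\}^r\to\RR$. For $0\le\gamma\le1$ we have $\sum_I\gamma^{|I|}\hat g(I)^2\le\|g\|_{1+\gamma}^2$. If $g$ has degree at most $q$ and $p\ge2$, then $\|g\|_p\le(p-1)^{q/2}\|g\|_2$.
\end{fact}

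For a function $g$ on $S_N$, write $g^\pi(x)=g(x\pi)$. Put $\Delta g=\frac N2\EE_\tau(g-g^\tau)$, where $\tau$ is a uniform transposition. The operator $\Delta$ is positive semidefinite and commutes with translations, and $e^{-t\Delta}$ is a Markov operator for $t\geq0$.

\begin{fact}\label{fact:SN}
The operator $\Delta$ preserves level $j$, and its eigenvalues there are at least $j/2$. Level $j$ has dimension at most $N^{2j}$, and every $g$ in it satisfies $\|g\|_\infty\le N^j\|g\|_2$.
\end{fact}

Indeed, level $j$ is the sum of the isotypic components of the partitions $\alpha$ with $\alpha_1=N-j$ \cite{EFP11}. On such a component a uniform transposition acts as the scalar $\sum_i\alpha_i(\alpha_i-2i+1)/(N(N-1))\le(\alpha_1-1)/(N-1)$ \cite{DS81}. The $N^{2j}$ products of $j$ variables span $\Pol_j$. Finally, on a translation-invariant space of dimension $u$ we have $\|g\|_\infty\le\sqrt u\|g\|_2$.

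\section{Main Results}

\subsection{PTF Hardness at Polynomial Degree}

\begin{theorem}[PTF Hardness]\label{thm:main}
There is an absolute constant $c>0$ such that the following holds. Fix $d\ge3$, a base graph $H$, and $\delta\in(0,1]$ satisfying \eqref{eq:KS}. Then there is $C=C(H,\delta)$ such that every polynomial $f$ of degree at most $n^c$ satisfies
\[
\sP^S(f\ge0)\le C\sqrt{\sQ^S(f\ge0)}+Cn^{-c}.
\]
The same holds with $\sP,\sQ$ in place of $\sP^S,\sQ^S$.
\end{theorem}

\begin{corollary}\label{cor:ramanujan}
Let $H$ be Ramanujan or bipartite Ramanujan, and let $\delta>0$. Then no PTF of degree at most $n^c$ achieves strong detection between $\sQ^S$ and $\sP^S$, or between $\sQ$ and $\sP$.
\end{corollary}

\begin{remark}
In the bipartite case we let the test know the two sides. If they are hidden by a random relabelling, condition on the relabelling and apply Jensen's inequality to get the same bound.
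\end{remark}

Both statements are proved in Section~\ref{sec:main-proof}.

\subsection{Low-Degree Hardness at Linear Degree}

\begin{theorem}[Low-Degree Hardness]\label{thm:ld}
Under the assumptions of Theorem~\ref{thm:main}, there are constants $c_0>0$ and $C$, depending on $H$ and $\delta$, such that $\Adv_{\le c_0n}(\sQ,\sP)\le C$.
\end{theorem}

Every function of a matching has degree at most $dn/2$. So linear degree is the best possible whenever the two laws are statistically distinguishable, as they are for nontrivial $H$ and small $\delta$ \cite[Theorem 3.10]{Yu26}. The proof is in Section~\ref{sec:ld}.

\subsection{From Low-Degree Hardness to PTF Hardness}

\begin{theorem}[Transfer]\label{thm:transfer}
There is an absolute constant $C_*$ such that the following holds. Let $N\ge3$, $D\ge1$ and $K\ge(D\log N)^{C_*}$. Let $\mu$ be the uniform distribution on $S_N$, let $\nu$ be any distribution on $S_N$, and put $A=\Adv_{\le K}(\mu,\nu)$. Then every $f\in\Pol_D$ satisfies
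\[
\Big|\nu(f\ge0)-\big\langle\sL^{\le K},\One\{f\ge0\}\big\rangle\Big|\le\frac{C_*A}{D\log N}.
\]
In particular, $\nu(f\ge0)\le A\sqrt{\mu(f\ge0)}+C_*A/(D\log N)$.
\end{theorem}

The proof is in Section~\ref{sec:transfer}. The case $\sL^{\le K}=1$ has the following consequence.

\begin{corollary}\label{cor:fool}
For $0<\eps\le1/2$ and $K\ge(D\log(2n)/\eps)^{C}$, every $K$-wise independent distribution on $\{0,1\}^n$ fools every degree-$D$ PTF with error at most $\eps$.
\end{corollary}

\subsection{Proof Overview of the PTF Hardness Result}

For Theorem~\ref{thm:ld}, we represent level $j$ by coefficient arrays with vanishing marginals. These replace the Fourier basis. The noise contracts level $j$ by about $(1-\delta)^j$. The planted expectation becomes a sum over subgraphs, in which each path contributes a power of $B\Pi$. This sum converges under \eqref{eq:KS}.

For Theorem~\ref{thm:transfer}, we first show that $f$ is nearly constant on a typical random subcube of $S_N$. Averaging the reciprocal of the size of $f$ over the subcubes through a point on which $f$ is mostly negative gives a function $\psi\ge0$ with $f\psi\approx-\One\{f<0\}$. Such averages have very accurate low-degree approximations under $\mu$, which we mark with a tilde. We would like to deduce that under $\nu$, a negative value of $\wt{f\psi}$ forces a negative value of $f$. The difficulty is that $f$ may be so large on rare inputs that $f\wt\psi-\wt{f\psi}$ is not small in any norm.

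We therefore run a random walk from a sample of $\nu$ until it mixes. Each step is uniform in a subcube, and the subcubes are weighted to avoid the large values of $f$. A disagreement between $f$ and its predicted value survives each step with probability $e^{-\mathrm{poly}(D\log N)}$, whatever the coefficients of $f$ are. The endpoint of the walk is nearly uniform, and there disagreements are far rarer than that. So they were rare at the start.

\section{Tools for Random Matchings}\label{sec:tools}

\begin{fact}\label{fact:invariant}
Let $V$ be a set of stubs. Suppose a function of $M$ is invariant under all side-preserving permutations of the stubs that fix $V$ pointwise. Then it has degree at most $|V|/2$.
\end{fact}

\begin{proof}
The orbit of $M$ is determined by its pairs inside $V$. So the function is a linear combination of the $Y^A$ with $V(A)\subseteq V$.
\end{proof}

Regard a function $c:\sM_j\to\RR$ as an array $c(s_1,t_1,\dots,s_j,t_j)$ indexed by stubs, equal to zero unless the pairs $\{s_i,t_i\}$ form a matching of size $j$. Call $c$ \emph{harmonic} if its sum over any one index is zero. Put $g_c=\sum_{A\in\sM_j}c(A)Y^A$.

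\begin{lemma}\label{lem:harmonic}
For $1\le j\le N/4$, level $j$ consists of the functions $g_c$ with $c$ harmonic. For such $c$,
\[
\|g_c\|_2^2\ge(b/N)^j\sum_{A\in\sM_j}c(A)^2 .
\]
\end{lemma}

\begin{proof}
The orthogonal complement of the harmonic vectors in $\RR^{\sM_j}$ is spanned by the indicators of the sets $\{A\cup\{\{s,t\}\}\}_t\subseteq\sM_j$, where $A\in\sM_{j-1}$ and $s\notin V(A)$. Such an indicator gives the polynomial $Y^A$. So $\Pol_j$ is spanned by $\Pol_{j-1}$ and the $g_c$ with $c$ harmonic.

Let $q_i\ge(b/N)^i$ be the $\sQ$-probability of containing a given element of $\sM_i$. Let $c$ be harmonic and let $A'$ be a matching with $|A'|\le j$. Splitting each $A$ into $A_0=A\cap A'$ and $A_1=A\setminus A'$ gives
\[
\langle g_c,Y^{A'}\rangle=\sum_{A_0\subseteq A'}q_{|A'|+j-|A_0|}\sum_{A_1:\,V(A_1)\cap V(A')=\emptyset}c(A_0\cup A_1).
\]
Summing one index outside $V(A')$ gives minus the sum of that index inside $V(A')$. Apply this to each of the $2|A_1|$ indices of $A_1$. The inner sum becomes the sum of $c(A)$ over all $A\supseteq A_0$ with $V(A)\subseteq V(A')$. If $|A'|<j$ there is no such $A$, so $g_c\perp\Pol_{j-1}$. The case $|A'|=j$ gives
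\[
\|g_c\|_2^2=\sum_{A_0}q_{2j-|A_0|}\sum_{|V|=2j}\Big(\sum_{A\supseteq A_0,\ V(A)=V}c(A)\Big)^2 .
\]
The terms with $|A_0|=j$ sum to $q_j\sum_Ac(A)^2$.
\end{proof}

Let $T$ be the Markov operator that deletes $r$ random pairs and rematches their stubs. Thus $\EE_\sP g=\EE_{\sP_0}Tg$. We bound $T$ by the local-to-global argument for high-dimensional expanders \cite{KO20,AL20}.

\begin{lemma}\label{lem:noise}
Let $0<\delta<1$. The operator $T$ preserves every level. Its norm on level $j$ is at most $(1-\delta+o(1))^j$, uniformly for $1\le j\le N/2-r$.
\end{lemma}

\begin{proof}
Put $E=N/2$. Let $\mathsf D:L^2(\sM_{i+1})\to L^2(\sM_i)$ average over the extensions of a matching by one pair. Then $T=(\mathsf D^r)^*\mathsf D^r$ is positive semidefinite. By Fact~\ref{fact:invariant}, $TY^A\in\Pol_{|A|}$. So $T$ preserves each level.

Let $h\in L^2(\sM_i)$ with $1\le i<E$. Then
\[
\|\mathsf D^*h\|_2^2=\frac1{i+1}\|h\|_2^2+\frac i{i+1}\,\EE\big[h(A\cup\{e\})h(A\cup\{e'\})\big],
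\]
where $A\in\sM_{i-1}$ is uniform and $e,e'$ are uniform disjoint pairs extending $A$. Put $u=E-i+1$. Given $A$, the pair $(e,e')$ is a uniform edge of the Kneser graph $K(2u,2)$ if $b=1$, and of the tensor product $K_u\times K_u$ if $b=2$. Both graphs have degree at least $(u-1)^2$ and second eigenvalue $1$. Therefore
\begin{equation}\label{eq:garland}
\|h\|_2^2-\|\mathsf D^*h\|_2^2\ge\frac i{i+1}\Big(1-\frac1{(E-i)^2}\Big)\big(\|h\|_2^2-\|\mathsf Dh\|_2^2\big).
\end{equation}

Take $g\ne0$ in level $j$ and put $g_i=\mathsf D^{E-i}g$. Then $g_{j-1}=0$, and $g_i\ne0$ for $i\ge j$. Put $a_i=\|g_{i-1}\|_2^2/\|g_i\|_2^2\le1$, so that $a_j=0$. From $\|g_i\|_2^2=\langle\mathsf D^*g_i,g_{i+1}\rangle$ we get $a_{i+1}\le\|\mathsf D^*g_i\|_2^2/\|g_i\|_2^2$. Applying \eqref{eq:garland} to $g_j,g_{j+1},\dots$ in turn gives $1-a_i\ge(1-o(1))j/i$ for $j\le i\le E-\sqrt E$. Hence
\[
\frac{\langle g,Tg\rangle}{\|g\|_2^2}=\prod_{i=E-r+1}^Ea_i\le\exp\Big(-(1-o(1))\sum_{E-r<i\le E-\sqrt E}\frac ji\Big)=(1-\delta+o(1))^j.\qedhere
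\]
\end{proof}

\section{Proof of PTF Hardness}\label{sec:main-proof}

Here we deduce the remaining statements of Section 3 from Theorems~\ref{thm:ld} and~\ref{thm:transfer}.

\subsection{Proof of Theorem~\ref{thm:main}}

If $b=2$, perfect matchings are the elements of $S_{N/2}$, with the same notion of degree, and we take $\nu=\sP$.

If $b=1$, number the stubs and map $\pi\in S_N$ to the matching $M(\pi)=\{\{\pi(2i-1),\pi(2i)\}\}_{i\le N/2}$. This map sends $\mu$ to $\sQ$, and each $Y_{st}$ has degree $2$ in $\pi$. Let $\nu$ be the law of a uniform preimage of $M\sim\sP$. For a monomial $g=X_{i_1a_1}\cdots X_{i_ja_j}$, the function $\bar g=\EE_\mu[g\mid M]$ satisfies the hypothesis of Fact~\ref{fact:invariant} with $V=\{a_1,\dots,a_j\}$. So $g\mapsto\bar g$ does not increase degree. Also $\EE_\nu g=\EE_\sP\bar g$ and $\|\bar g\|_2\le\|g\|_2$ for all $g$. Hence $\Adv_{\le K}(\mu,\nu)\le\Adv_{\le K}(\sQ,\sP)$.

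In both cases Theorem~\ref{thm:ld} bounds the advantage of $\nu$ at degree $K=\lfloor c_0n\rfloor$. Put $c=1/(2C_*)$ and $D=2\lceil n^c\rceil$. For large $n$, Theorem~\ref{thm:transfer} applies and gives
\begin{equation}\label{eq:multi}
\sP(f\ge0)\le C\sqrt{\sQ(f\ge0)}+Cn^{-c}\qquad\text{whenever }\deg f\le n^c .
\end{equation}

Let $Z$ count loops and pairs of parallel edges, so that $Z\in\Pol_2$. If $W>\max|f|$, then $f-WZ\ge0$ exactly when $f\ge0$ and the graph is simple. Apply \eqref{eq:multi} to $f-WZ$, divide by the $\sP$-probability of simplicity, and use Fact~\ref{fact:simple}. Small $n$ are covered by increasing $C$. \qed

\subsection{Proof of the Corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:ramanujan}]
Fact~\ref{fact:ramanujan} gives \eqref{eq:KS}. By Theorem~\ref{thm:main}, a PTF that accepts the null law with probability $o(1)$ also accepts the lift with probability $o(1)$.
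\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fool}]
Assume $n\ge2$. Map $\pi\in S_{2n}$ to the bits $\One\{\pi(2i-1)<\pi(2i)\}$, each of which has degree $2$. Let $\nu$ be the law of a uniform preimage of a sample of the given distribution. The conditional expectation of a monomial given the bits depends only on the bits whose positions the monomial involves. So $\sL^{\le K}=1$. Apply Theorem~\ref{thm:transfer} with degree $\max\{2D,\lceil C_*/\eps\rceil\}$.
\end{proof}

\section{Proof of Low-Degree Hardness}\label{sec:ld}

If $\delta=1$ then $\sP=\sQ$, so assume $\delta<1$. By \eqref{eq:KS} we can fix $\lambda_1$ and $\rho$ with
\[
\lambda(H)<\lambda_1<\rho\sqrt{d-1},\qquad\rho(1-\delta)<1 .
\]

\begin{proposition}\label{prop:noiseless}
If $c_0$ is small enough, then for $1\le j\le c_0n$ and $g$ in level $j$,
\[
|\EE_{\sP_0}g|\le C\rho^j(1-4c_0)^{-2j}\|g\|_2 .
\]
\end{proposition}

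Throughout the proof, write $g=g_c$ with $c$ harmonic.

\subsection{Reduction to Independent Labels}

\paragraph{Edges.}
Condition on $\sigma$. A given set of $u$ disjoint pairs lying over an edge $e$ of $H$ is present with probability $1/(m)_u$. If $e$ is a half-loop, the probability is $1/((m-1)(m-3)\cdots(m-2u+1))$. In both cases it equals $m^{-u}\EE X_e^u$ with $X_e=m/\Gamma_e$. Here $\Gamma_e$ has the law $\mathrm{Gamma}(m+1)$ in the first case and $\chi^2_{m+1}$ in the second.

Take the $X_e$ independent, and obtain $J_X$ from $J$ by multiplying the entries that belong to $e$ by $X_e$. Then
\[
\EE_{\sP_0}g=m^{-j}\,\EE_X\EE_\sigma\sum_{A\in\sM_j}c(A)\prod_{\{s,t\}\in A}J_X(\sigma_s,\sigma_t).
\]
In each index, $c$ sums to zero over the stubs of each side. So the pushforward of $c$ under $\sigma$ is orthogonal to $\sT$ in each index. We may therefore replace $J_X$ by $\bar J=\Pi J_X\Pi$.

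\paragraph{Vertices.}
By Cauchy's formula,
\[
(m)_u=m^u\int_{-\pi}^{\pi}e^{\mathrm iu\theta}\varpi(\theta)\,d\theta,\qquad
\varpi(\theta)=\frac{m!}{2\pi m^m}e^{me^{\mathrm i\theta}-\mathrm im\theta},\qquad|\varpi(\theta)|\le C\sqrt m\,e^{-m\theta^2/5}.
\]
Let $W$ be the set of vertices touched by $A$. A side-preserving labelling of $W$ that uses label $u$ exactly $n_u$ times has probability $\prod_u(m)_{n_u}/\prod_{\text{sides}}(n/b)_{|W\cap\text{side}|}$. Apply Cauchy's formula to each factor of the numerator. This gives
\begin{equation}\label{eq:representation}
\EE_{\sP_0}g=\EE_X\int_{[-\pi,\pi]^k}m^{-j}\sum_Ac(A)\kappa_A\Phi(A)\prod_{u\in V(H)}\varpi(\theta_u)\,d\theta,
\end{equation}
where $1\le\kappa_A\le(1-4c_0)^{-2j}$ and
\[
\Phi(A)=\EE^{\mathrm{ind}}\Big[\prod_{v\in W}e^{\mathrm i\theta_{x_v}}\prod_{\{s,t\}\in A}\bar J(\sigma_s,\sigma_t)\Big].
\]
Under $\EE^{\mathrm{ind}}$ the labels $x_v$ are independent and uniform on their sides, and the stubs are colored as before. By Cauchy--Schwarz and Lemma~\ref{lem:harmonic},
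\begin{equation}\label{eq:Z}
\Big|m^{-j}\sum_Ac(A)\kappa_A\Phi(A)\Big|\le(1-4c_0)^{-2j}\|g\|_2\sqrt Z,\qquad Z=\Big(\frac N{bm^2}\Big)^j\sum_{A\in\sM_j}|\Phi(A)|^2 .
\end{equation}

\subsection{Summing over Subgraphs}

\begin{lemma}\label{lem:Z}
There are constants $\eps_0>0$ and $C$ such that, for all small enough $c_0$ and all $j\le c_0n$,
\[
Z\le C\rho^{2j}\exp\big(C\sqrt{c_0}\,n|\theta|^2\big)\qquad\text{whenever }|\theta|\le\eps_0\text{ and }\max_e|X_e-1|\le\eps_0 .
\]
\end{lemma}

\begin{proof}
View $A$ as a multigraph on $W$. Suppose it has $a$ leaves and $t$ branch vertices, that is, vertices of degree at least $3$. Its edges split into $p$ paths and $q$ cycle components. The paths end at leaves or branch vertices, and their interior vertices have degree $2$. Then $a+3t\le2p\le a+dt$ and $p\le j$.

Let $\Theta$ be the diagonal matrix on $\vec E$ whose entry at a directed edge with tail $u$ is $e^{\mathrm i\theta_u}$. Averaging over the label and colors at a vertex of degree $2$ inserts the matrix $\frac b{kd(d-1)}\Theta R$, restricted to the side of that vertex. When $b=2$, $\bar J$ exchanges the sides and $\Theta R$ preserves them, so one such restriction per path or cycle implies all the others.

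At $\theta=0$ and $X=1$, the matrix $\Theta R\bar J$ is the transpose of $B\Pi$. So its operator norm is less than $\lambda_1$ for a suitable norm on vectors. By continuity, for small $\eps_0$ we have $\|(\Theta R\bar J)^i\|\le C\lambda_1^i$ for all $i$. A leaf contributes the vector $\frac b{kd}\Theta\One_{\text{side}}$, whose image under $\Pi$ has norm at most $C|\theta|$. Given the labels and colors at the branch vertices, the paths and cycles are independent. Hence
\[
|\Phi(A)|\le\Big(\frac{b\lambda_1}{kd(d-1)}\Big)^jC^{p+q}|\theta|^a .
\]
Put $\zeta=\lambda_1^2/(\rho^2(d-1))<1$ and $N_1=N(d-1)/b$. Since $N=kdm$,
\[
Z\le\rho^{2j}\sum_{A\in\sM_j}(\zeta/N_1)^{j}C^{p+q}|\theta|^{2a}.
\]

There are $N_1$ ways to choose a vertex on a given side together with an ordered pair of its stubs. So the paths joining two given stubs have total weight at most $C\sum_{i\ge1}\zeta^i/N_1\le C/n$. The sets of cycles have total weight at most $\exp(C\sum_{i\geq1}\zeta^i)\le C$.

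There are at most $(dn)^a/a!$ choices for the leaves with their stubs, and at most $(2^dn)^t/t!$ choices for the branch vertices with their stubs. These choices determine $p$, and the $2p$ stubs can be paired into paths in at most $(2p)^p$ ways. The pairings and paths thus contribute at most $(Cp/n)^p$. Since $p\le c_0n$ and $p-t\ge(a+t)/2$,
\[
\frac{n^t}{t!}\Big(\frac{Cp}n\Big)^p\le\frac{(Cp)^t}{t!}(Cc_0)^{(a+t)/2}\le(C\sqrt{c_0})^{a+t},
\]
where the last step uses $p^t/t!\le e^p\le e^{d(a+t)}$. Altogether,
\[
Z\le C\rho^{2j}\sum_{a,t\ge0}\frac{(C\sqrt{c_0}\,n|\theta|^2)^a}{a!}(C\sqrt{c_0})^t,
\]
which proves the lemma.
\end{proof}

\subsection{Concluding the Proof}

\begin{proof}[Proof of Proposition~\ref{prop:noiseless}]
By \eqref{eq:representation} and \eqref{eq:Z}, it suffices to show that
\[
\EE_X\int_{[-\pi,\pi]^k}\sqrt Z\;m^{k/2}e^{-m|\theta|^2/5}\,d\theta\le C\rho^j .
\]
On the region of Lemma~\ref{lem:Z} this is a Gaussian integral, and the bound holds once $c_0$ is small.

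Elsewhere use $|\Phi(A)|\le\max_eX_e^j$ and $|\sM_j|\le N^{2j}/j!$, which give $\sqrt Z\le(Cn/j)^{j/2}\max_eX_e^j$. We have $\EE X_e^{2j}\le4^j$ for $j\le m/8$, and $\Pr(|X_e-1|>\eps_0)\le2e^{-\Omega(n)}$. By Cauchy--Schwarz, this region contributes at most $C(Cn/j)^{j/2}e^{-c_1n}$, where $c_1>0$ does not depend on $c_0$. For small $c_0$ this is at most $C\rho^j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ld}]
Decrease $c_0$ so that $c_0n\le N/2-r$ for large $n$, and so that $\rho(1-\delta)(1-4c_0)^{-2}<\zeta_1$ for some $\zeta_1<1$. Split $g\in\Pol_{\lfloor c_0n\rfloor}$ into its levels $g_j$. For large $n$, Lemma~\ref{lem:noise} and Proposition~\ref{prop:noiseless} give
\[
\EE_\sP g=\sum_j\EE_{\sP_0}Tg_j\le C\sum_j\zeta_1^j\|g_j\|_2\le C\|g\|_2.\qedhere
\]
\end{proof}

\section{Proof of the Transfer Theorem}\label{sec:transfer}

No graphs appear in this section, so we reuse letters from the earlier sections. All constants are absolute. We fix the parameters
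\begin{equation}\label{eq:parameters}
\ell=\lceil4D\log N\rceil,\quad\eta=\ell^{-60},\quad L=\ell^{62},\quad s=L^2\ell^5,\quad\theta=e^{-\ell^3}.
\end{equation}
If $K\ge N$, then $\sL^{\le K}=d\nu/d\mu$ and there is nothing to prove. So, taking $C_*$ large, we may assume that $N$ and $\ell$ are large, and that $N>K\ge s^{C}$ for any constant $C$ that we need.

\subsection{Auxiliary Results on the Cube}

We write $|\cdot|$ for the Euclidean norm of a vector.

\begin{lemma}\label{lem:angle}
Let $F$ be a nowhere zero vector-valued polynomial of degree at most $q$ on $\{0,1\}^r$, and let $m\ge2$ be an integer. Let $x$ be uniform, and obtain $y$ by flipping each bit of $x$ independently with probability $1/m$. Then
\[
\EE\sin^2\angle(F(x),F(y))\le4q/\sqrt m .
\]
\end{lemma}

\begin{proof}
Following Peres \cite{Per04}, place the coordinates in $m$ random buckets and flip whole buckets, starting from a uniform point. This does not increase the degree. So it suffices to prove the bound when $r=m$ and $y$ is a uniform neighbor of $x$. We may assume that $2q\le\sqrt m$.

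Let $G_0$ be the adjacency matrix of the cube. Its eigenvalue on the Fourier characters of degree $i$ is $m-2i$. Let $G$ be the weighted adjacency matrix in which the edge $xy$ has weight $\cos\angle(F(x),F(y))$. Let $F_c$ denote the coordinates of $F$. If $p$ has degree at most $i$ and $g=|F|p$, then
\[
\langle g,Gg\rangle=\sum_c\langle pF_c,G_0(pF_c)\rangle\ge(m-2i-2q)\|g\|_2^2 .
\]
These $g$ form a space of dimension $\sum_{u\le i}\binom mu$. By the Courant--Fischer theorem, the $j$th largest eigenvalue of $G$ is at least that of $G_0$ minus $2q$, for every $j$. Both spectra are symmetric about zero because the cube is bipartite. So corresponding eigenvalues differ by at most $2q$. Taking root mean squares gives
\[
m\,\EE\cos^2\angle(F(x),F(y))=2^{-m}\operatorname{tr}G^2\ge(\sqrt m-2q)^2\ge m-4q\sqrt m.\qedhere
\]
\end{proof}

For $S\subseteq[r]$, let $F_{x,S}$ be the restriction of $F$ to the subcube through $x$ with free coordinates $S$.

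\begin{lemma}[Restriction Lemma]\label{lem:restriction}
Let $p$ be a nowhere zero real polynomial of degree at most $q$ on $\{0,1\}^r$, where $q\ge1$. Let $x$ be uniform, and let $S_1$ contain each coordinate independently with probability $\alpha$. Then
\[
\EE\,\frac{\Var(p_{x,S_1})}{\|p_{x,S_1}\|_2^2}\le C(q^4\alpha)^{1/7}.
\]
\end{lemma}

\begin{proof}
Put $\eps=(q^4\alpha)^{1/7}$, which we may assume is at most $1/2$. Put $m=\lceil q^2/\eps^4\rceil$ and $\beta=\eps^2/(qm)$.

Fix $S_1$ and work on the cube of the other coordinates. There $F(x)=p_{x,S_1}$ is a vector-valued polynomial of degree at most $q$, with $|F(x)|=\|p_{x,S_1}\|_2$. Let $S$ contain each of these coordinates with probability $\beta$. Let $\varrho_{x,S}$ be the probability density on $\{0,1\}^S$ proportional to $|F_{x,S}|^2$. Define the \emph{tilted law} by drawing $S$, drawing $x$ uniformly outside $S$, and drawing $x_S$ from $\varrho_{x,S}$.

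\emph{The tilted law is within $C\eps$ of uniform in total variation.} Let $x$ be uniform. Let $S'$ be the union of $S$ and an independent random set of density $2/m$. Let $y$ agree with $x$ outside $S'$, be uniform on $S'\setminus S$, and have $y_S\sim\varrho_{x,S}$.

If instead $y_S\sim\varrho_{y,S}$, then $y$ would have the tilted law. The total variation distance between $\varrho_{x,S}$ and $\varrho_{y,S}$ is at most
\[
\big(1-\langle\sqrt{\varrho_{x,S}},\sqrt{\varrho_{y,S}}\rangle^2\big)^{1/2}\le\sin\angle(F_{x,S},F_{y,S}).
\]
Apply Lemma~\ref{lem:angle} to $x\mapsto F_{x,S}$, as a function of the coordinates outside $S$. It shows that the law of $y$ is within $2\sqrt q\,m^{-1/4}\le2\eps$ of the tilted law.

Now condition on $x$ and $S'$. Each element of $S'$ lies in $S$ independently with some probability $\gamma\le\beta m/2$, and $y_{S'}$ has density $\bar\varrho=\EE_S\varrho_{x,S}$. The Fourier coefficient $\hat\varrho_{x,S}(I)$ vanishes unless $I\subseteq S$. By Cauchy--Schwarz and Fact~\ref{fact:hyper},
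\[
\|\bar\varrho\|_2^2\le\EE_S\sum_I\gamma^{|I|}\hat\varrho_{x,S}(I)^2\le\EE_S\|\varrho_{x,S}\|_{1+\gamma}^2\le(1+2\gamma)^{2q}\le e^{2\eps^2}.
\]
The third inequality holds because $\varrho_{x,S}$ is a sum of squares of polynomials of degree at most $q$. So the law of $y$ is also within $C\eps$ of uniform, and the claim follows.

\emph{The ratio is small under the tilted law.} Fix $S_1$, $S$ and the coordinates outside $S_1\cup S$. Averaging the ratio in the lemma over $x_S\sim\varrho_{x,S}$ gives the fraction of the Fourier weight of $p_{x,S_1\cup S}$ that lies on sets meeting $S_1$. Given $S_1\cup S$, each of its elements lies in $S_1$ with probability at most $\alpha/\beta$. So the expected fraction is at most $q\alpha/\beta\le2\eps$. The ratio lies in $[0,1]$, so the two claims prove the lemma.
\end{proof}

\subsection{Random Cubes in the Symmetric Group}

A \emph{word of rate $t$} is a sequence $w=(\tau_1,\dots,\tau_r)$ of independent uniform transpositions, where $r$ is Poisson with mean $tN$. Words have rate $\eta$ unless stated otherwise. For $z\in\{0,1\}^r$ put $w^z=\tau_1^{z_1}\cdots\tau_r^{z_r}$. Let $[w]$ be the law of $w^z$ for uniform $z$. We multiply probability measures on $S_N$ by convolution and identify a permutation with its point mass. Thus $x[w]$ is the law of $xw^z$. Write $g_{x,w}(z)=g(xw^z)$.

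For a bounded function $\phi$ on the probability measures on $S_N$, define
\[
\sE_t\phi(x)=\EE_w\,\phi(x[w]),\quad\text{where $w$ has rate $t$,}\qquad\text{and}\qquad\sE=\sE_\eta .
\]

\paragraph{Tame words.}
View the letters of $w$ as the edges of a multigraph on $[N]$. Let $h(w)$ be the largest number of edges in a component. Call $w$ \emph{tame} if $h(w)\le2\log N$.

The edge count of the component of a given point is dominated by that of a Galton--Watson tree with Poisson$(2t)$ offspring. For $t\le1/20$ we have $\exp(2t(2e-1))\le2$. By induction on the depth, the edge count $Y$ of this tree satisfies $\EE e^Y\le2$. So for these rates
\begin{equation}\label{eq:tame}
\EE e^{h(w)}\le2N,\qquad\Pr(w\text{ is not tame})\le2/N .
\end{equation}

The value $w^z(i)$ depends only on the letters in the component of $i$. Hence $p_{x,w}$ has degree at most $jh(w)$ when $p\in\Pol_j$. If $w$ is tame and $p\in\Pol_{2D}$, this degree is at most $\ell$, and $r\le N\log N$. Any polynomial $q$ of degree at most $\ell$ on such a cube satisfies
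\begin{equation}\label{eq:PZ}
\max|q|\le N^\ell\|q\|_2,\qquad\Pr_z\big(|q(z)|\ge\|q\|_2/2\big)\ge9^{-\ell}/2 .
\end{equation}
The first bound is Cauchy--Schwarz over at most $N^{2\ell}$ Fourier coefficients. The second is the Paley--Zygmund inequality with Fact~\ref{fact:hyper}.

\paragraph{Re-rooting.}
Given $w$ and $z$, let $w'$ have letters $u_i^{-1}\tau_iu_i$, where $u_i=\tau_{i+1}^{z_{i+1}}\cdots\tau_r^{z_r}$. Then $w^{z\oplus z'}=w^z(w')^{z'}$ for all $z'$. For fixed $z$, the map $w\mapsto w'$ is a bijection that preserves the components and their edge counts. Thus, for uniform $x$ and $z$,
\begin{equation}\label{eq:reroot}
[w]=w^z[w'],\qquad h(w')=h(w),\qquad(xw^z,w')\text{ has the same law as }(x,w).
\end{equation}
In particular, the conditional law of $x$ given $U=x[w]$ is $U$.

\begin{corollary}\label{cor:flat}
Let $p\in\Pol_{2D}$ be nowhere zero. Let $U=x[w]$, where $x$ is uniform and $w$ has rate $t\le2\eta$. Then $\EE[\Var_U(p)/\EE_Up^2]\le C\ell^{-8}$.
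\end{corollary}

\begin{proof}
Take a word $v$ of rate $1/20$. Restrict $p_{x,v}$ at a uniform point to a random set of coordinates of density $20t$. By re-rooting and Poisson thinning, the result is distributed as $p_{x,w}$, up to a shift of the cube. Lemma~\ref{lem:restriction} and \eqref{eq:tame} give the bound $C(\ell^4\eta)^{1/7}+2/N\le C\ell^{-8}$.
\end{proof}

\paragraph{Fourier weights.}
For every function $g$, every $\xi\ge0$, uniform $x$, and $w$ of rate $t$,
\begin{equation}\label{eq:weights}
\EE_{x,w}\sum_I\xi^{|I|}\hat g_{x,w}(I)^2=\big\|e^{(\xi-1)t\Delta/2}g\big\|_2^2 .
\end{equation}
To see this, let $P_\tau^\pm g=(g\pm g^\tau)/2$. These are orthogonal projections, and $\hat g_{x,w}(I)=(P^\pm_{\tau_1}\cdots P^\pm_{\tau_r}g)(x)$, with minus signs at the positions in $I$. The operator $\EE_\tau(P_\tau^++\xi P^-_\tau)=1+(\xi-1)\Delta/N$ commutes with all of them. So for a fixed length $r$, the left side is $\langle g,(1+(\xi-1)\Delta/N)^rg\rangle$. Averaging over $r$ gives \eqref{eq:weights}.

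\subsection{Polynomial Approximation}

We measure smoothness by the norms
\[
\|g\|_{(t)}=\max\big\{\|g\|_\infty,\ \|e^{t\Delta}g\|_2\big\},
\]
which are nondecreasing in $t$. Call $g$ \emph{admissible} if $\|g\|_\infty\le1$ and $\|g\|_{(1/s)}\le N$. Translates of admissible functions are admissible.

\begin{lemma}\label{lem:smooth}
Let $|\phi|\le1$. Then $\|\sE_t\phi\|_{(t/2)}\le1$. Suppose also that $p\in\Pol_{2D}$, and that $|p|\le1$ on the support of $U$ whenever $\phi(U)\ne0$. Then $p\,\sE\phi$ is admissible.
\end{lemma}

\begin{proof}
Since $x$ is in the support of $x[w]$, we have $|p\,\sE\phi|\le1$. By \eqref{eq:reroot}, every $g$ satisfies
\[
\langle g,p\,\sE_t\phi\rangle=\EE_{x,w}\,\phi(x[w])\langle g_{x,w},p_{x,w}\rangle .
\]
For $p=1$, the identity \eqref{eq:weights} with $\xi=0$ bounds this by $\|e^{-t\Delta/2}g\|_2$. The first claim follows by duality.

For the second, take $t=\eta$ and $\xi=e^{-1/(2D)}$. When $\phi(x[w])\neq0$ we have $\sum_I\xi^{-|I|}\hat p_{x,w}(I)^2\le e^{h(w)}$. By Cauchy--Schwarz, \eqref{eq:tame} and \eqref{eq:weights}, the display is at most $\sqrt{2N}\,\|e^{-\eta\Delta/(8D)}g\|_2$. Finally, $\eta/(8D)\ge1/s$.
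\end{proof}

Truncating a smooth function at a low degree gives only an $L^2$ approximation, and we need an $L^8$ one. The next lemma is analogous to the heat smoothing estimate of Mendel and Naor on the cube \cite{MN14}.

\begin{lemma}\label{lem:approx}
Let $0<t\le1$, and let $u\ge1$ be an integer. There is a linear operator $\Lambda$ that commutes with translations, takes values of degree at most $Cu(\log N/t)^C$, and satisfies $\|g-\Lambda g\|_8\le e^{-u}\|g\|_{(t)}$ for all $g$.
\end{lemma}

\begin{proof}
Splitting the expansion of $(z+(1-z))^{2m}$ in the middle gives $1=z^ma(z)+(1-z)^mb(z)$. The coefficients of each of $a$, $b$ and $(1-z)^mb$ have absolute sum at most $9^m$.

Let $\kappa=27^{-4}$ and $Z=e^{-\kappa t\Delta/m}$, and put $g'=Z^ma(Z)g$. The operator $Z$ contracts both $L^2$ and $L^\infty$. So $\|g-g'\|_\infty\le9^m\|g\|_{(t)}$, and
\[
\|g-g'\|_2\le9^m\sup_{\lambda\ge0}\big[(\kappa t\lambda/m)^me^{-t\lambda}\big]\|g\|_{(t)}\le(9\kappa)^m\|g\|_{(t)} .
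\]
Using $\|\cdot\|_8\le\|\cdot\|_2^{1/4}\|\cdot\|_\infty^{3/4}$ and $Z^m=e^{-\kappa t\Delta}$, we get, for any $t>0$,
\[
\|g-g'\|_8\le3^{-m}\|g\|_{(t)},\qquad\|g'\|_{((1+\kappa)t)}\le9^m\|g\|_{(t)} .
\]

Assume $\|g\|_{(t)}=1$. Starting from $g_0=g$, repeat this step with $t_i=(1+\kappa)^it$ and $m_i=3(u+1)4^i$. Then $\|g_i\|_{(t_i)}\le9^{m_i/3}$ and $\|g_i-g_{i+1}\|_8\le3^{-m_i/3}$. Stop at the first $i$ with $t_i\ge4\log N$. At that point $m_i\le Cu(\log N/t)^C$. By Fact~\ref{fact:SN}, the level-$j$ part of $g_i$ is bounded pointwise by $N^{-j}9^{m_i/3}$. Let $\Lambda g$ be the projection of $g_i$ onto $\Pol_{m_i}$. This adds an error of at most $3^{-m_i/3}$, so the total error is at most $3^{-u}$.
\end{proof}

\begin{lemma}\label{lem:product}
If $\|g_i\|_{(t)}\le1$ for $1\le i\le m$, then $g=g_1\cdots g_m$ satisfies $\|g\|_{(t/(32m^2))}\le2\sqrt m$.
\end{lemma}

\begin{proof}
Let $x$ be uniform, let $w$ have rate $t/(16m)$, and put
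\[
Q^2=\max_i\sum_I(32m)^{|I|}\widehat{(g_i)}_{x,w}(I)^2 .
\]
By \eqref{eq:weights}, $\EE Q^2\le m$. By Fact~\ref{fact:hyper}, the homogeneous part of degree $j$ of $(g_i)_{x,w}$ has $L^{2m}$ norm at most $4^{-j}Q$. By H\"older's inequality, a product of such parts of degrees $j_1,\dots,j_m$ has $L^2$ norm at most $4^{-\sum j_i}Q^m$. Its degree is at most $\sum j_i$. Hence
\[
\Big(\sum_I4^{|I|}\hat g_{x,w}(I)^2\Big)^{1/2}\le\sum_{j_1,\dots,j_m\ge0}2^{-\sum j_i}Q^m=(2Q)^m .
\]
Since $\sum_I\hat g_{x,w}(I)^2\le1$, H\"older's inequality gives $\sum_I4^{|I|/m}\hat g_{x,w}(I)^2\le4Q^2$. Take expectations, and use \eqref{eq:weights} with $4^{1/m}-1\ge1/m$.
\end{proof}

The next lemma will show that approximation preserves positivity even under $\nu$.

\begin{lemma}\label{lem:sqrt}
If $0\le\phi\le1$, there is a function $G$ with $\|G^2-\sE\phi\|_\infty\le Ce^{-s}$ and $\|G\|_{(s^{-9})}\le e^{Cs^2}$.
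\end{lemma}

\begin{proof}
Replace $\phi$ by $\max\{\phi,e^{-s}\}$, and put $\psi=\sE\phi$. Write a word of rate $\eta$ as a concatenation of $m=128s^3$ independent words $w_1,\dots,w_m$ of rate $\eta/m$. Define
\[
\phi_i(U)=\EE\,\phi\big([w_1]\cdots[w_{i-1}]\,U\,[w_{i+1}]\cdots[w_m]\big),\qquad\beta=\frac1m\sum_i\sE_{\eta/m}(\log\phi_i).
\]
Fix $x$. The law of a word is invariant under conjugation, so $\phi_i(x[w_i])=\EE[\phi(x[w])\mid w_i]$.

As a function of $w$, the ratio $\phi(x[w])/\psi(x)$ is a probability density bounded by $e^s$. Its marginals are $\varrho_i=\phi_i(x[w_i])/\psi(x)\ge e^{-s}$. Relative entropy with respect to a product measure is superadditive, so $\sum_i\EE\varrho_i\log\varrho_i\le s$. For $u\ge e^{-s}$ we have $|\log u|\le2s|u-1|$. By Pinsker's inequality,
\[
|\beta(x)-\log\psi(x)|\le\frac{2s}m\sum_i\EE|\varrho_i-1|\le2s\sqrt{2s/m}=\frac14 .
\]

Thus $\sqrt\psi=e^{\beta/2}\sqrt{1+v}$, where $v=\psi e^{-\beta}-1$ satisfies $|v|\le0.29$, and $|\beta|\le s$. Replace both exponentials by their Taylor polynomials of order $10s$, and the square root by its Taylor polynomial of order $s$. The result $G$ is within $Ce^{-s}$ of $\sqrt\psi$ everywhere. It is a polynomial in $\psi$ and $\beta/s$ of degree at most $Cs^2$, whose coefficients have absolute sum at most $e^{Cs^2}$. By Lemma~\ref{lem:smooth}, both $\psi$ and $\beta/s$ have $\|\cdot\|_{(\eta/(2m))}\le1$. Apply Lemma~\ref{lem:product} to each monomial, and use $\eta\ge1/s$.
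\end{proof}

From now on $\Lambda$ is the operator of Lemma~\ref{lem:approx} with $t=s^{-9}$ and $u=s^3$, and we write $\wt g=\Lambda g$. We take $C_*$ so large that $\Lambda$ has values of degree at most $K/4$.

\begin{proposition}\label{prop:calculus}
The following hold.
\begin{enumerate}
\item[(a)] If $g$ is admissible, then $\|g-\wt g\|_8\le e^{-s}$ and $\EE_\nu\wt g^2\le4A$.
\item[(b)] If $g_1,\dots,g_4$ are admissible and $g_1g_2=g_3g_4$, then $\EE_\nu|\wt g_1\wt g_2-\wt g_3\wt g_4|\le CAe^{-s}$.
\item[(c)] If $0\le\phi\le1$, then $\EE_\nu\max\{0,-\wt{\sE\phi}\}\le CAe^{-s}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Every $q$ of degree at most $K/2$ satisfies $\EE_\nu q^2\le A\|q\|_4^2$, and hence $\EE_\nu|q|\le A\|q\|_4$. With Lemma~\ref{lem:approx}, this gives (a). By (a) and H\"older's inequality, $\|\wt g_1\wt g_2-\wt g_3\wt g_4\|_4\le Ce^{-s}$, which gives (b). For (c), take $G$ from Lemma~\ref{lem:sqrt}. Then $\|G\|_\infty\le2$ and $\|G-\wt G\|_8\le e^{-s}$, so $\|\wt G^2-\wt{\sE\phi}\|_4\le Ce^{-s}$. Since $\wt G^2\ge0$, the negative part of $\wt{\sE\phi}$ is at most $|\wt G^2-\wt{\sE\phi}|$.
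\end{proof}

\subsection{Predicting a Polynomial with Unbounded Coefficients}

Fix $p\in\Pol_D$. Call a probability measure $U$ \emph{bounded} if $|p|\le1$ on its support. Define
\[
o(U,w)=\One\{w\text{ is tame and }U[w]\text{ is bounded}\},\qquad a(U)=\EE_w\,o(U,w).
\]
If $a(U)>0$, then $U$ is bounded.

\begin{proposition}\label{prop:predict}
Let $0\le\phi\le1$ vanish wherever $a<1/2$, and put $\psi=\sE\phi$. Then
\[
\nu\big(p\ge0\text{ and }\wt{p\psi}\le-\theta\big)\le CA\theta .
\]
\end{proposition}

\begin{proof}
Put $\gamma=e^{-L\ell^4}$, $\eps=e^{-s/4}$ and $\theta_j=\frac12\theta^2e^{-j\ell^2}$. By \eqref{eq:parameters}, we have $\gamma^{-L}\sqrt\eps\le\sqrt\gamma$ and $4\eps\le\theta_L$. Define
\[
\chi=\sE\One\{\text{bounded}\},\qquad p^*=\wt{p\chi}/\wt\chi,\qquad\err=|p-p^*|,
\]
with $p^*=0$ where $\wt\chi=0$. We think of $p^*$ as the predicted value of $p$. Throughout, $y\sim\nu$. The functions to which we apply Proposition~\ref{prop:calculus}(a) and (b) are admissible by Lemma~\ref{lem:smooth}.

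\paragraph{Step 1: Local predictions agree with $p^*$.}
Let $0\le\omega\le1$ and $\pi\in S_N$. Suppose that $U\pi$ is bounded whenever $\omega(U)\ne0$, and put $\Omega=\sE\omega$. Let $\sB(\omega,\pi)$ be the set of $y$ at which one of the following fails:
\begin{equation}\label{eq:agree}
\wt\Omega(y)>0,\qquad\wt\chi(y\pi)\ge\eps/2,\qquad\Big|p^*(y\pi)-\frac{\wt{p^\pi\Omega}(y)}{\wt\Omega(y)}\Big|\le2\eps .
\end{equation}
We claim that
\begin{equation}\label{eq:bad}
\EE_\nu\big[|\wt\Omega|\,\One_{\sB(\omega,\pi)}\big]\le CA\sqrt\eps .
\end{equation}
By conjugation invariance, $\chi^\pi-\Omega$ is the image under $\sE$ of the function $\One\{U\pi\text{ is bounded}\}-\omega(U)$, which takes values in $[0,1]$. Also $(p\chi)^\pi\cdot\Omega=\chi^\pi\cdot(p^\pi\Omega)$. By Proposition~\ref{prop:calculus} and Markov's inequality, outside an event of probability $CA\eps$ we have
\[
\wt\Omega(y)\ge-\eps^3,\qquad\wt\chi(y\pi)\ge\wt\Omega(y)-\eps^3,\qquad\big|\wt{p\chi}(y\pi)\wt\Omega(y)-\wt\chi(y\pi)\wt{p^\pi\Omega}(y)\big|\le\eps^3 .
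\]
These imply \eqref{eq:agree} when $|\wt\Omega(y)|\ge\eps$. The points with $|\wt\Omega|<\eps$ contribute at most $\eps$ to \eqref{eq:bad}. The exceptional event contributes at most $CA\sqrt\eps$, by Cauchy--Schwarz and $\EE_\nu\wt\Omega^2\le4A$.

\paragraph{Step 2: A weighted walk.}
For $1\le j\le L$, independently draw a word $w_j$ and a uniform point $z_j$ of its cube. Put $\pi_0=\mathrm{id}$ and $\pi_j=\pi_{j-1}w_j^{z_j}$. Define weights by $\omega_0=\phi$ and
\[
\omega_j(U)=\omega_{j-1}(U)\,\frac{o(U\pi_{j-1},w_j)}{a(U\pi_{j-1})}\quad\text{if }a(U\pi_{j-1})\ge\gamma,\qquad\omega_j(U)=0\quad\text{otherwise.}
\]
Then $0\le\omega_j\le\gamma^{-L}$, and $\omega_j$ does not depend on $z_j$. Let $\kappa_j(U)=\omega_j(U)\One\{a(U\pi_j)<\gamma\}$ be the weight lost at time $j$. Then
\begin{equation}\label{eq:flow}
\omega_j=\EE_{w_{j+1}}\omega_{j+1}+\kappa_j .
\end{equation}

Let $U=x[v]$, where $x$ is uniform and $v$ is an independent word. The law of $U$ is invariant under right multiplication. We claim that every function $G\ge0$ satisfies
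\begin{equation}\label{eq:stationary}
\EE[\omega_j(U)G(U\pi_j)]\le2\,\EE[a(U)G(U)] .
\end{equation}
For $j=0$ this holds because $\phi\le2a$. For the inductive step, apply the claim at time $j$ to
\[
G'(V)=\One\{a(V)\ge\gamma\}\,\EE_{w,z}[o(V,w)G(Vw^z)]/a(V).
\]
This bounds the left side at time $j+1$ by $2\,\EE[o(U,w)G(Uw^z)]$. By \eqref{eq:reroot}, $o(U,w)=o(Uw^z,w')$, and $(Uw^z,w')$ has the same law as $(U,w)$. So the bound equals $2\,\EE[a(U)G(U)]$, as required.

Let $\bar\kappa_j$ be the average of $\kappa_j$ over the walk. It takes values in $[0,1]$ by \eqref{eq:flow}. Taking $G=\One\{a<\gamma\}$ in \eqref{eq:stationary} gives $\|\sE\bar\kappa_j\|_2^2\le\EE\bar\kappa_j(U)\le2\gamma$. Apply Proposition~\ref{prop:calculus}(c) to $\gamma^L\kappa_j$ for each outcome of the walk, and use the linearity of $\Lambda$. This gives
\begin{equation}\label{eq:loss}
\EE\big|\wt{\sE\kappa_j}(y)\big|\le\EE_\nu\wt{\sE\bar\kappa_j}+CA\gamma^{-L}e^{-s}\le CA\sqrt\gamma .
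\end{equation}
Here and below, the expectation is over $y$ and the independent walk.

\paragraph{Step 3: A wrong prediction survives the walk.}
Put $\Omega_j=\sE\omega_j$ and
\[
m_j=\EE\big[|\wt\Omega_j(y)|\,\One\{\err(y\pi_j)\ge\theta_j\}\big].
\]
Let $1\le j\le L$. Fix $y$, the walk up to time $j-1$, and $w_j$, and suppose that $\wt\Omega_j(y)\ne0$. Then $w_j$ is tame. For $z$ in the cube of $w_j$, write $\pi(z)=\pi_{j-1}w_j^z$ and
\[
q(z)=p(y\pi(z))-\wt{p^{\pi(z)}\Omega_j}(y)\big/\wt\Omega_j(y).
\]
Since $\Lambda$ is linear, $q$ is a linear combination of the functions $z\mapsto p(x\pi(z))$ with $x\in S_N$. So it has degree at most $\ell$. By \eqref{eq:PZ}, if $|q(0)|\ge\theta_{j-1}/2$, then $|q(z_j)|\ge2\theta_j$ with probability at least $e^{-\ell^2}$ over $z_j$.

Step 1 applies to $\omega=\gamma^L\omega_j$, both with $\pi=\pi_{j-1}$ and with $\pi=\pi_j$. Outside the two corresponding bad sets, $|q(0)|$ is within $2\eps$ of $\err(y\pi_{j-1})$, and $|q(z_j)|$ is within $2\eps$ of $\err(y\pi_j)$. By \eqref{eq:bad}, the integral of $|\wt\Omega_j|$ over each bad set is at most $CA\sqrt\gamma$. Starting from \eqref{eq:flow} and \eqref{eq:loss}, we obtain
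\begin{align*}
m_{j-1}&\le\EE\big[|\wt\Omega_j(y)|\,\One\{\err(y\pi_{j-1})\ge\theta_{j-1}\}\big]+CA\sqrt\gamma\\
&\le\EE\big[|\wt\Omega_j(y)|\,\One\{|q(0)|\ge\theta_{j-1}/2\}\big]+CA\sqrt\gamma\\
&\le e^{\ell^2}\,\EE\big[|\wt\Omega_j(y)|\,\One\{|q(z_j)|\ge2\theta_j\}\big]+CA\sqrt\gamma\\
&\le e^{\ell^2}\big(m_j+CA\sqrt\gamma\big).
\end{align*}

\paragraph{Step 4: The prediction is right at the end of the walk.}
The density of $y\pi_L$ with respect to $\mu$ is $e^{-L\eta\Delta}(d\nu/d\mu)$. By Fact~\ref{fact:SN} and duality, the level-$j$ part of a probability density has $L^2$ norm at most $N^j$. Since $L\eta\ge6\log N$, the density of $y\pi_L$ is at most $\sum_{j\ge0}N^{2j}N^{-3j}\le2$.

Outside a set of $\mu$-measure $C\eps$, both $|\wt\chi-\chi|$ and $|\wt{p\chi}-p\chi|$ are at most $\eps^3$. At such a point, $\wt\chi\ge\eps/2$ implies $\chi>0$. Then $|p|\le1$ there, and so $\err\le4\eps^2<\theta_L$. Thus the event that $\err(y\pi_L)\ge\theta_L$ and $y\notin\sB(\gamma^L\omega_L,\pi_L)$ has probability at most $C\eps$. By Cauchy--Schwarz and \eqref{eq:bad}, $m_L\le CA\gamma^{-L}\sqrt\eps\le CA\sqrt\gamma$. Step 3 now gives
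\begin{equation}\label{eq:m0}
m_0\le CALe^{L\ell^2}\sqrt\gamma\le A\theta^4 .
\end{equation}

\paragraph{Step 5: The sign of $p$.}
Apply Proposition~\ref{prop:calculus} to the identity $(p\psi)^2=\psi\cdot(p^2\psi)$. Outside an event of probability $CA\theta$,
\[
|\wt\psi|\le1/\theta,\qquad|\wt{p^2\psi}|\le1/\theta,\qquad\big|(\wt{p\psi})^2-\wt\psi\,\wt{p^2\psi}\big|\le\theta^2/2 .
\]
Suppose that these hold at $y$, that $p(y)\ge0$, and that $\wt{p\psi}(y)\le-\theta$. Then $|\wt\psi(y)|\ge\theta^3/2$. If $y\notin\sB(\phi,\mathrm{id})$, then \eqref{eq:agree} gives $p^*(y)\le-\theta^2+2\eps$, and so $\err(y)\ge\theta_0$. By \eqref{eq:bad} and \eqref{eq:m0}, all these $y$ together have probability at most $2\theta^{-3}(m_0+CA\sqrt\eps)\le CA\theta$.
\end{proof}

\subsection{Concluding the Proof}

Adding a small positive constant to $f$ does not change the set $\{f\ge0\}$. So we may assume that $f$ is nowhere zero. We first bound the number of scales that its values occupy.

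\begin{lemma}\label{lem:scales}
The function $\lceil\log_2|f|\rceil$ takes at most $e^{2\ell}$ values.
\end{lemma}

\begin{proof}
Let $M=N^{2D}$, and let $v(x)\in\{0,1\}^M$ list the products of $D$ variables at $x$. Then $f(x)$ is a linear function of $v(x)$. Scan $S_N$ in order of increasing $|f|$, and select each point whose vector is not in the span of the earlier ones. At most $M$ points are selected.

Given $x$, let $x'$ be the last point selected up to and including $x$. By Cramer's rule, $v(x)$ is a combination of the vectors selected so far, with coefficients at most $M!$ in absolute value. Hence $|f(x')|\le|f(x)|\le M\cdot M!\,|f(x')|$. The number of values is therefore at most $M(\log_2(M\cdot M!)+2)\le M^4\le e^{2\ell}$.
\end{proof}

Put $\Gamma=e^{\ell^2}$ and $\sigma(U)=(\EE_Uf^2)^{1/2}$. Call $U$ \emph{regular} if
\begin{enumerate}
\item[(i)] $\Var_U(f)\le\ell^{-4}\sigma(U)^2$ and $\Var_U(f^2)\le\ell^{-4}\sigma(U)^4$, and
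\item[(ii)] with probability at least $1/2$ over $w$, the word $w$ is tame and $|f|\le\Gamma\sigma(U)$ on the support of $U[w]$.
\end{enumerate}
Let $\sR$ be the set of regular $U$ with $\EE_Uf<0$, and define $F=f\cdot\sE(\One_\sR/\sigma)$.

\begin{lemma}\label{lem:F}
We have $\|1+F-\One\{f\ge0\}\|_4\le C/\ell$.
\end{lemma}

\begin{proof}
Let $x$ be uniform, let $v$ and $w$ be independent words, and put $U=x[v]$ and $U'=U[w]$. Apply Corollary~\ref{cor:flat} to $f$ and $f^2$. By Markov's inequality, both $U$ and $U'$ satisfy (i) except with probability $C\ell^{-4}$.

The law of $x$ given $U$ is $U$, and its law given $U'$ is $U'$. By Chebyshev's inequality, both $f(x)^2/\sigma(U)^2$ and $f(x)^2/\sigma(U')^2$ lie in $[1/2,3/2]$ except with probability $C\ell^{-4}$. In that case $\sigma(U')\le2\sigma(U)$. If also the concatenation $vw$ is tame, then $w$ is tame, and \eqref{eq:PZ} gives $|f|\le2N^\ell\sigma(U)\le\Gamma\sigma(U)$ on the support of $U'$. By \eqref{eq:tame} and Markov's inequality, $U$ is regular except with probability $C\ell^{-4}$.

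Given a regular $U$, the signs of $f(x)$ and $\EE_Uf$ differ with probability at most $2\ell^{-4}$. So $\One_\sR(U)=\One\{f(x)<0\}$ except with probability $C\ell^{-4}$. A regular $U$ also satisfies
\[
\EE_U\big(f/\sigma(U)-\operatorname{sgn}f\big)^4\le\EE_U\big(f^2/\sigma(U)^2-1\big)^2\le\ell^{-4}.
\]
By Jensen's inequality,
\[
\|F+\One\{f<0\}\|_4^4\le\EE\Big(\One_\sR(U)\frac{f(x)}{\sigma(U)}+\One\{f(x)<0\}\Big)^4\le C\ell^{-4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Let $t(U)$ be the least integer power of $2$ that bounds $|f|$ on the support of $U$. By Lemma~\ref{lem:scales}, it takes at most $e^{2\ell}$ values. For regular $U$ we have $\sigma(U)\le t(U)\le2\Gamma\sigma(U)$. For each value $t$, define
\[
p_t=\frac f{\Gamma t},\qquad\phi_t(U)=\frac{t}{2\Gamma\sigma(U)}\One\{U\in\sR,\ t(U)=t\},\qquad\psi_t=\sE\phi_t .
\]
Then $0\le\phi_t\le1$. By (ii), the pair $(p_t,\phi_t)$ satisfies the hypotheses of Proposition~\ref{prop:predict}. Moreover, $F=2\Gamma^2\sum_tp_t\psi_t$. Each $p_t\psi_t$ is admissible, so $\|F-\wt F\|_4\le2\Gamma^2e^{2\ell-s}\le1/\ell$. With Lemma~\ref{lem:F}, this gives
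\begin{equation}\label{eq:square}
\big\|(1+\wt F)^2-\One\{f\ge0\}\big\|_2\le C/\ell .
\end{equation}

If $\wt F(y)\le-1/\ell$, then some $t$ satisfies $\wt{p_t\psi_t}(y)\le-(2\ell\Gamma^2e^{2\ell})^{-1}\le-\theta$. By Proposition~\ref{prop:predict} and a union bound,
\[
\nu(f\ge0\text{ and }\wt F\le-1/\ell)\le CAe^{2\ell}\theta\le A/\ell .
\]
If instead $\wt F(y)>-1/\ell$, then $(1+\wt F(y))^2\ge1-2/\ell$. The polynomial $(1+\wt F)^2$ has degree at most $K$. So by \eqref{eq:square},
\[
\nu(\wt F>-1/\ell)\le\big\langle\sL^{\le K},(1+\wt F)^2\big\rangle+\frac2\ell\le\big\langle\sL^{\le K},\One\{f\ge0\}\big\rangle+\frac{CA}\ell .
\]
Adding the last two displays gives the required upper bound on $\nu(f\ge0)$. The same bound for $-f$ gives the lower bound, because $\langle\sL^{\le K},1\rangle=1$. The final assertion of the theorem follows by Cauchy--Schwarz.
\end{proof}

\end{document}
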